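# A triple-logarithmic truthful auction for submodular bidders, and the limit of item prices for XOS bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a prior-free combinatorial auction for $m$ items and submodular bidders that approximates the optimal welfare within $O(\log\log\log m)$. It is universally truthful, obviously strategyproof, and runs in polynomial time with value and demand queries. This improves exponentially on the $O((\log\log m)^2)$ bound of Assadi, Kesselheim and Singla. We also prove that item prices cannot achieve this for XOS bidders. For them the best ratio is $\Theta(\log\log m)$, even with adaptive personalized prices, deferred acceptance and unlimited computation.

## 1. Introduction

Feldman, Gkatzelis, Gravin and Schoepflin [FGGS] asked how much welfare clock auctions must lose, and whether randomization can replace a prior. Clock auctions are the basic obviously strategyproof (OSP) mechanisms [Li17]. For single-parameter bidders the question is now settled: the ratio is $\Theta(\log n/\log\log n)$, with or without a prior [A+26].

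We study the same question for combinatorial auctions with $n$ bidders and a set $M=[m]$ of items. With independent priors, posted item prices give a 2-approximation for XOS bidders [FGL15]. Without priors, the published bounds for efficient truthful mechanisms are as follows.

| Source | Submodular and XOS | Subadditive |
|---|---|---|
| [DNS06] | $O(\log^2 m)$ | |
| [D07] | | $O(\log m\log\log m)$ |
| [KV12] | $O(\log m)$ | |
| [D16] | $O(\sqrt{\log m})$ | |
| [AS19] | $O((\log\log m)^3)$ | |
| [AKS21] | $O((\log\log m)^2)$ | $O((\log\log m)^3)$ |

All these mechanisms allocate by posting item prices or by selling the grand bundle. Ron and Schoepflin [RoS25] observed that the last one is OSP. They proved a lower bound of $8/7$ for randomized OSP mechanisms and asked whether a constant ratio is possible.

### Definitions

Valuations are monotone, with $v(\emptyset)=0$. Write $v(j\mid S)=v(S\cup\{j\})-v(S)$. A valuation is *submodular* if $v(j\mid S)$ is nonincreasing in $S$. It is *XOS* if it is a maximum of nonnegative additive functions. Submodular valuations are XOS, and XOS valuations are subadditive.

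A *demanded bundle* at item prices $p$ maximizes $v(S)-p(S)$, and a *demand query* returns one. Logarithms are base 2, and $m$ is assumed large.

The following is the multi-item form of the adaptive single-price clock auctions of [FGGS]. In a **single-price auction**, the seller visits each bidder once, in an adaptive order. She offers him a price vector in $[0,\infty]^M$, and he names a demanded bundle. She then learns his entire valuation. At the end she either accepts any collection of disjoint named bundles, or gives all items to one bidder. She may randomize and use unlimited computation. This class contains every sequential posted-item-price mechanism.

### Results

**Theorem 1.** For submodular bidders there is a prior-free single-price auction with approximation ratio $O(\log\log\log m)$. It is a distribution over deterministic OSP mechanisms, and hence universally truthful. It runs in polynomial time, using value queries and at most one demand query per bidder.

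**Theorem 2.** For XOS bidders, every prior-free single-price auction has approximation ratio $\Omega(\log\log m)$.

So item prices cannot give a constant approximation for XOS bidders, and randomization cannot replace a prior. The two theorems also separate submodular from XOS bidders. Theorem 2 is tight.

**Proposition 3.** There is an auction of the kind in Theorem 1 with ratio $O(\log\log m)$ for XOS bidders and $O((\log\log m)^2)$ for subadditive bidders.

A recent preprint of Rubinstein and Singla [RuS26] addresses this line of work. I could not consult its theorem statements, and I claim no priority for Proposition 3. By Theorem 2, no single-price guarantee that holds for XOS bidders can reach the bound of Theorem 1.

## 2. Searching a short list of prices

This section shows that if each item has a suitable list of $R$ candidate prices, the loss is $O(\log R)$. The phases and the coupling in Lemma 5 follow [AKS21]. Their binary search is replaced by a weighted-majority update [LW94].

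Let $R\ge2$, $\kappa=\lceil\log R\rceil$ and $T=14\kappa$.

**The auction.**

1. With probability $1/2$, sell $M$ as one bundle by an ascending clock and stop.
2. Put each bidder independently and uniformly into one of $N_0,N_1,N_2,N_3$. Let $\psi=\max_{i\in N_0}v_i(M)$. Stop if $N_0=\emptyset$ or $\psi=0$.
3. Using $\psi$, queries to $N_1\cup N_2$ and fresh coins, give each item a list of at most $R$ prices. Each price starts with weight 1.
4. Assign each bidder of $N_3$ independently to a uniform phase in $[T]$. In each phase, do the following.
   - Put all items on sale, each at a weighted median of its list.
   - Let the bidders of this phase, in index order, take demanded bundles from the items not yet taken in this phase.
   - For each sold item, halve the weights of the list prices at most its current price. For each unsold item, halve the weights of those at least its current price.
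5. Make one uniformly random phase binding. The other phases allocate and charge nothing.

Fix the coins. Outside Step 1, each bidder either receives nothing whatever he says, or chooses once at prices he cannot influence. Thus the auction is OSP.

Fix a bidder $i^*$ maximizing $v_i(M)$. **Throughout Sections 2 and 3 we condition on reaching Step 2 with $i^*\in N_0$.** This event has probability $1/8$ and gives $\psi=v_{i^*}(M)\le\mathrm{OPT}$. No item sells at a price above $\psi$.

A *run* consists of Steps 2–4. Let $\mathrm{Rev}$ be its total revenue over all $T$ phases. Then $\mathrm{Rev}\le T\cdot\mathrm{OPT}$, and the expected actual revenue is $\mathbb E[\mathrm{Rev}]/T$.

**Lemma 4.** Let $b$ be on the list of item $j$. Suppose $j$ sells at a price at least $b$ in at most $\kappa$ phases. Then it remains unsold at a price at most $b$ in at least $T/4$ phases.

*Proof.* Each phase halves at least half of the weight, so the final total weight is at most $R(3/4)^T$. Hence the weight of $b$ is halved at least $T\log(4/3)-\kappa$ times. It is halved only when $j$ sells at a price at least $b$, or remains unsold at a price at most $b$. Finally, $T\log(4/3)-2\kappa\ge T/4$. ∎

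**Lemma 5.** Suppose the bidders are XOS, and each run determines a set $G\subseteq M$ and list prices $(b_j)_{j\in G}$ such that:

- (a) each $j\in G$ sells at a price at least $b_j$ in at most $\kappa$ phases;
- (b) $\Pr[i\in N_0,\ j\in G]\ge1/20$ for all $i\ne i^*$ and all $j$;
- (c) $\mathbb E[b(G)]\le2\,\mathbb E[\mathrm{Rev}]+\mathrm{OPT}/40+\psi$.

Then the approximation ratio is $O(T)$.

*Proof.* Let $(O_i)$ be an optimal allocation. Choose $w_j\ge0$ with $w(O_i)=v_i(O_i)$ and $w(S)\le v_i(S)$ for all $S\subseteq O_i$.

Fix $i\ne i^*$ and all coins except his group, his phase and the binding phase. Consider the run in which $i\in N_0$. Suppose instead that $i$ is in $N_3$ and in phase $\tau$, and that $\tau$ is binding. This has probability $1/(4T^2)$. Nothing changes before his turn, so he can buy, at the same prices, any items left unsold in phase $\tau$ of the original run.

Summing over $\tau$ and applying Lemma 4, his expected utility is at least
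$$\frac1{16T}\,\mathbb E\Big[\sum_{j\in O_i\cap G}(w_j-b_j)^+\ \Big|\ i\in N_0\Big]
=\frac1{4T}\,\mathbb E\Big[\mathbf 1_{i\in N_0}\sum_{j\in O_i\cap G}(w_j-b_j)^+\Big].$$
Sum over $i\neq i^*$ and add the revenue. By (b) and (c), the conditional expected welfare is at least
$$\frac1{4T}\Big(\frac{\mathrm{OPT}-\psi}{20}-\mathbb E[b(G)]+4\,\mathbb E[\mathrm{Rev}]\Big)\ge\frac{\mathrm{OPT}/40-2\psi}{4T}.$$
Step 1 contributes $\psi/2$ to the unconditional expected welfare, which is therefore at least $\mathrm{OPT}/(1280T)$. ∎

Let $L=\lceil\log m\rceil+2$. The *ladder* is the set of prices $2^l\psi/m$ for $0\le l<L$. Its top price exceeds $\psi$.

*Proof of Proposition 3.* Use the ladder as every list, so that $T=O(\log\log m)$. Take $G=M$, and let $b_j$ be the lowest ladder price above all sale prices of $j$. Then $b(M)\le2\,\mathrm{Rev}+\psi$, and Lemma 5 gives the XOS bound.

For subadditive bidders, use Lemma 4 to assign each $j\in O_i$ to one phase in which it is unsold at a price at most $b_j$. In the coupling above, the utilities of bidder $i$ over the $T$ phases sum to at least $v_i(O_i)-b(O_i)$. The same summation gives conditional expected welfare at least $(\mathrm{OPT}-5\psi)/(4T^2)$. Step 1 pays for the term in $\psi$. ∎

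## 3. Submodular bidders: proof of Theorem 1

We construct lists of length $R=O(\log\log m)$.

The difficulty is that a bidder's willingness to pay for one item depends on all the other prices. We compute *sketches* of the bidders that do not depend on the auction's prices. We also give half of the items random prices. This leaves each bidder a cheap random bundle, and submodularity then prevents him from paying much more than his sketch predicts.

### 3.1 The lists

Let $k_1=L^5$ and $k_{t+1}=k_t^2$. Let $s$ be the first index with $k_s\ge m$. Then $s=O(\log\log m)$ and $k_s<m^2$. An *$r$-sample* of a set keeps each element independently with probability $r$.

For each scale $t\le s$, put $k=k_t$ and $r=k^{-4}$, and run the following procedure. It combines threshold greedy on samples, as in [KMVV13], with the price doubling of [KV12].

**Sketching.** Start with thresholds $c_j=\psi/m$. Process the bidders in index order. For bidder $i$, start with $D_i=\emptyset$ and scan $j=1,\dots,m$:

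- Let $W_{ij}=v_i(j\mid Z)$, where $Z$ is an $r$-sample of the current $D_i$.
- Let $u_{ij}$ be the median of $\Theta(\log(nm))$ independent draws of $W_{ij}$.
- Add $j$ to $D_i$ if $u_{ij}\ge c_j$.

After the scan, if $i\in N_1$, double $c_j$ for every $j\in D_i$.

The auction computes only the sketches of $N_1\cup N_2$. The other sketches change no threshold and are used only in the analysis.

Write $u^t_{ij}$ for the sketch at scale $t$, and put
$$U_j^t=\max\Big\{\psi/m,\ \max_{i\in N_2}u^t_{ij}\Big\}\quad(t\le s),\qquad U_j^{s+1}=\psi.$$
Let $g_1=2$, and let $g_t=\sqrt{k_{t-1}}=k_t^{1/4}$ for $t\ge2$. Independently for each item $j$:

- With probability $1/2$, it is a *noise item*. Its list is one uniformly random ladder price.
- Otherwise it is *tracked*. Its list is
$$\big\{\,4U_j^t\,g_t^{-l}\ :\ 1\le t\le s+1,\ \ 0\le l\le\lceil5\log_{g_t}k_t\rceil\,\big\}.$$

Scale 1 contributes $O(\log L)$ prices, and each other scale contributes 21. We can therefore take $s\le R=O(\log\log m)$, which gives $T=O(\log\log\log m)$. The construction takes polynomial time. It remains to verify the hypotheses of Lemma 5.

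### 3.2 The sketches have small total size

Let $\mathcal E$ be the event that the following hold at every scale.

- (E1) For all $i,j$, a fresh draw of $W_{ij}$ is at most $u_{ij}$ with probability at least $1/4$, and at least $u_{ij}$ with probability at least $1/4$.
- (E2) Each item belongs to at most $\lambda=100L$ of the sets $D_i$.

Hoeffding's inequality and a union bound give (E1) with probability $1-o(1)$.

For (E2), note that $u_{ij}\le\psi$, so $c_j$ doubles at most $L$ times. The set $D_i$ is determined before the group of bidder $i$ is examined. Thus each $i\ne i^*$ with $j\in D_i$ doubles $c_j$ with conditional probability $1/4$. So (E2) fails for a given item and scale with probability at most $\Pr[\mathrm{Bin}(100L,1/4)\le L]\le m^{-3}$. Hence $\Pr[\mathcal E]\ge19/20$.

**Lemma 6.** On $\mathcal E$, at each scale $k=k_t$ with $t\le s$,
$$\sum_i u_i(D_i)\le4k^4\,\mathrm{OPT},\qquad\sum_jU_j^t\le9k^4\,\mathrm{OPT}.$$
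The second bound also holds for $t=s+1$.

*Proof.* Since $r\lambda\le1$, we can allocate the items independently so that each $j$ goes to each bidder with $j\in D_i$ with probability exactly $r$. Bidder $i$ then receives an $r$-sample of $D_i$. Summing marginals in index order and using (E1), its expected value is
$$r\sum_{j\in D_i}\mathbb E[W_{ij}]\ge r\,u_i(D_i)/4.$$
These values sum to at most $\mathrm{OPT}$, which proves the first bound.

A doubling by bidder $i$ raises $c_j$ by at most $u_{ij}$. So the final thresholds sum to at most $\psi+\sum_i u_i(D_i)$. Moreover, $U_j^t$ is at most the final $c_j$ plus $\sum_{i:j\in D_i}u_{ij}$. This proves the second bound. For $t=s+1$, use $m\le k_{s+1}$. ∎

### 3.3 Bidders pay little more than their sketches

For $i\in N_3$, let $X_i$ be the bundle he takes and $p_{ij}$ the prices he faces. Define
$$\Delta_t=\sum_{i\in N_3}\sum_{j\in X_i}(p_{ij}-u^t_{ij})^+.$$

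**Lemma 7.** Fix all coins except those choosing the noise items and their prices, and suppose $\mathcal E$ holds. Then $\mathbb E[\Delta_t]\le\mathrm{OPT}/k_t$ for every $t\le s$.

*Proof.* Write $k=k_t$, and drop the superscript $t$.

*Step 1: cheap prices at which items rarely sell.* Let $p_j^*$ be the lowest ladder price such that, given that $j$ is a noise item at this price, $j$ sells in some phase with probability at most $k^{-2}$. The top price qualifies.

If $p_j^*$ is not the bottom price, then $j$ sells at price $p_j^*/2$ with probability at least $1/(2Lk^2)$. Therefore
$$\sum_jp_j^*\le\psi+4Lk^2\,\mathbb E[\mathrm{Rev}]\le5LTk^2\,\mathrm{OPT}.\tag{1}$$

*Step 2: a random bundle for each bidder.* Choose an integer $q=O(L)$ with $m^2\lambda(3/4)^q\le m^{-4}$. Put $\bar r=1-(1-r)^q$, so that $\bar r\le qk^{-4}\le1/(2L)$.

Each item $j$ is independently a noise item at price $p_j^*$ with probability $1/(2L)$. Subsample these items, using extra coins, to obtain an $\bar r$-sample $Y$ of $M$. The extra coins do not affect the run, so
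$$\Pr[j\in Y\text{ and }j\text{ sells in some phase}]\le\bar r/k^2.\tag{2}$$

Let $Y_i=Y\cap D_i$. The set $Y$ is distributed as a union of $q$ independent $r$-samples. By (E1) and submodularity, the inequality
$$v_i\big(j\mid Y_i\cap[j-1]\big)\le u_{ij}\tag{3}$$
fails with probability at most $(3/4)^q$. It always holds if $D_i=\emptyset$, and at most $m\lambda$ bidders have $D_i\ne\emptyset$. So (3) holds for all $i,j$ except with probability $m^{-4}$.

*Step 3: an exchange.* Assume (3), and fix $i\in N_3$. Let $Y_i'$ consist of the items of $Y_i$ that never sell. They are available to bidder $i$ at prices $p^*$. Let $A=\{j\in X_i:p_{ij}>u_{ij}\}$.

Start from $X'=(X_i\setminus A)\cup Y_i'$. Add the items of $Y_i\setminus Y_i'$ in index order, and then add $A$. Whenever an item $j$ is added, the current set contains $Y_i\cap[j-1]$. The final set contains $X_i$. By (3) and submodularity,
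$$v_i(X_i)\le v_i(X')+u_i(Y_i\setminus Y_i')+u_i(A).$$
Bidder $i$ weakly prefers $X_i$ to $X'$, so $p_i(A)-p^*(Y_i')\le v_i(X_i)-v_i(X')$. Together these give
$$\sum_{j\in X_i}(p_{ij}-u_{ij})^+=p_i(A)-u_i(A)\le p^*(Y_i)+u_i(Y_i\setminus Y_i').$$

*Step 4: summing.* When (3) fails, use $\Delta_t\le T\cdot\mathrm{OPT}$. By (1), (2), (E2) and Lemma 6,
$$\mathbb E[\Delta_t]\le\bar r\lambda\sum_jp_j^*+\frac{\bar r}{k^2}\sum_iu_i(D_i)+\frac{T\cdot\mathrm{OPT}}{m^4}
\le\Big(\frac{5q\lambda LT+4q}{k^2}+\frac T{m^4}\Big)\mathrm{OPT}.$$
The first numerator is $O(L^4)$, and $L^5\le k<m^2$. So the bound is at most $\mathrm{OPT}/k$ for large $m$. ∎

### 3.4 Completing the proof

Call $i\in N_3$ an *outlier* for $(j,t)$ if $u^t_{ij}>U^t_j$. If $\mathcal E$ holds, let $G$ be the set of tracked items with at most $\kappa$ outliers at each scale $t\le s$. Otherwise let $G=\emptyset$.

Let $a_j$ be the $(\kappa+1)$-st highest sale price of $j$, or $0$ if it sells fewer times. Let $b_j$ be the lowest list price above $a_j$. One exists because $4\psi$ is on the list. **Condition (a)** of Lemma 5 holds by definition.

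**Condition (b).** Fix $N_0$, $N_1$ and all sketches. The remaining bidders go to $N_2$ or $N_3$ by independent fair coins. For $(j,t)$ to have more than $\kappa$ outliers, the $\kappa+1$ remaining bidders with the largest $u^t_{ij}$ must all go to $N_3$. The probability that this happens at some scale is at most $s2^{-\kappa-1}\le1/2$. Hence
$$\Pr[i\in N_0,\ j\in G]\ge\Big(\frac14-\frac1{20}\Big)\cdot\frac12\cdot\frac12=\frac1{20}.$$

**Condition (c).** If $j\in G$ and $a_j>0$, then $\kappa+1$ different bidders take $j$ at prices at least $a_j$. At each scale, one of them is not an outlier. Thus
$$\sum_{j\in G}(a_j-U_j^t)^+\le\Delta_t\qquad(t\le s).\tag{4}$$

For $j\in G$, let $t$ be the first scale with $a_j\le2U_j^t$. Scale $s+1$ always qualifies. The list prices of scale $t$ show that
$$b_j\le g_ta_j+4U_j^t/k_t^5.$$
If $t=1$, the first term is $2a_j$. If $t\ge2$, then $a_j>2U_j^{t-1}$, so the first term is at most $2\sqrt{k_{t-1}}\,(a_j-U_j^{t-1})^+$.

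Now use $\sum_ja_j\le\mathrm{Rev}$, inequality (4), and Lemmas 6 and 7:
$$\mathbb E[b(G)]\le2\,\mathbb E[\mathrm{Rev}]+\mathrm{OPT}\sum_{t\ge1}\Big(\frac2{\sqrt{k_t}}+\frac{36}{k_t}\Big).$$
The last sum is $o(1)$. Lemma 5 gives the ratio $O(T)=O(\log\log\log m)$. ∎

## 4. XOS bidders: proof of Theorem 2

Notation is reset in this section.

Each bidder will own some hidden valuable items. Bidders can also *attack* the items of others, by wanting them at a much lower value. To deter an attack, the seller must use hints learned from earlier bidders. Doing so leaves a statistical trace in her prices. The next bidder's demand decodes that trace and makes a better-informed attack. The idea of tracing comes from fingerprinting codes [BS98] and their use in adaptive data analysis [HU14].

For large $n$, put
$$K=2^{10n},\quad\varepsilon=K^{-2},\quad\gamma=\varepsilon2^{-2^n},\quad\delta=\gamma^{10},\quad\eta=\delta^{2n}=2^{-c},\quad N=\eta^{-4}.$$
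Here $c=O(n2^n)$ is an integer. “Whp” means with failure probability $\exp(-N^{\Omega(1)})$. We use only $2^{O(n)}$ such events, so whp they all hold. We write $B+i$ for $B\cup\{i\}$.

### 4.1 The random instance

There are $N$ *blocks*. The items of a block are the binary strings of length $K+c$. Thus $m\le2^{2K}$ and $\log\log m\le10n+1$. Give each item mass $2^{-(K+c)}$. **Item values and prices are quoted per unit mass.**

Each block $\beta$ independently draws a *type* with the following independent components:

- a uniform *owner* $o\in[n]$;
- a *height* $h\in[n]$, with $\Pr[h=d]=\pi_d$ proportional to $\delta^d$;
- a uniform *level* $\theta\in\{0,\dots,K-1\}$, written with $10n$ bits, most significant first;
- a uniform item $\omega$ of the block;
- a uniform $y_\beta\in\{0,\dots,K-1\}$ and a uniform $U_\beta\in[1,2]$.

Note that $\pi_d\ge\delta^n$. For every nonempty $B\subseteq[n]$, the block also has a *flag* $X_{\beta,B}$. It is an independent fair bit if $|B|\le h$, and $0$ otherwise.

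Let $I_\beta(u)$ be the set of items of $\beta$ that agree with $\omega$ in the first $u$ bits. It has mass $2^{-u}$.

Let $\theta^d$ be the shortest prefix of $\theta$ containing $d$ zeros, or all of $\theta$ if there is none. For a prefix $\nu$, let $x(\nu)$ be the integer obtained by padding $\nu$ with zeros. Write $x_d=x(\theta^d)$, so that $0=x_0\le x_1\le\dots\le\theta$.

**Hints.** For $|B|=d\ge1$, the *hint* $H_B$ lists the triple $(\beta,\theta^d,I_\beta(x_d))$ for each block with $X_{\beta,B}=1$. A possible value of a depth-$d$ hint is *short* if it has at most $2\pi_dN$ triples. All true hints are short whp. There are at most $\exp(O(K\pi_dN))$ short values.

**Tables.** For each nonempty $B\not\ni i$, bidder $i$ has a table $C_{i,B}$. It has a row $C_{i,B}(H)\in\{0,1\}^N$ for each possible hint $H$ of depth $|B|+1$. Fill all tables with independent fair bits. Then *plant* flags in the true row by setting
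$$C_{i,B}(H_{B+i})_\beta=X_{\beta,B}\qquad\text{for all blocks with }o=i,\ h=|B|.\tag{5}$$

**Lemma 8.** Fix a collection of tables. Condition on all types, all flags not planted in this collection, and the bits originally drawn for the other tables. Then the tables in the collection are independent and uniform.

*Proof.* Reveal these tables and their planted flags in decreasing order of $|B|$. When we reach $C_{i,B}$, its true row index $H_{B+i}$ is already determined. Its planted flags are still independent fair bits, because nothing revealed so far depends on them. So the table is conditionally uniform. ∎

### 4.2 The valuations

**Main value.** Let $a_i$ be additive, with value $2^\theta$ on $I_\beta(\theta)$ in each block with owner $i$ and height $n$. Each such block contributes 1. Put $V=N\pi_n/n$. Whp, $a_i(M)=(1+o(1))V$ for all $i$.

**Attacks.** For a possible hint $H$ and a *stake* $\sigma>0$, let $A^i_{H,\sigma}$ be additive. It has value $4\sigma2^{x(\nu)}$ on $I$ for every $(\beta,\nu,I)\in H$ with $\beta$ not owned by $i$. Its total is at most $4\sigma|H|$.

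**Tests.** A *test* is a triple $\tau=(d,\nu,y)$, where $1\le d<n$, $\nu$ is a possible value of $\theta^d$, and $0\le y<K$. Its stake is
$$\sigma_\tau=\min\{2^{y-x(\nu)},\eta\}.$$
Fix bidder $i$. Let $Q_\tau$ be the set of his blocks with $h=d$, $\theta^d=\nu$ and $y_\beta=y$. Its expected size $q_\tau$ satisfies
$$q_\tau\ge\frac{\pi_dN}{nK^2}\ge\gamma\pi_dN,\qquad\eta N\le\gamma^2q_\tau.$$
Whp, $q_\tau/2\le|Q_\tau|\le2q_\tau$.

The *probe items* of $\beta\in Q_\tau$ are $J_\beta=I_\beta(\max\{x(\nu),y+c\})$. They have total mass $\sigma_\tau2^{-y}$. Let $J_\tau=\bigcup_{\beta\in Q_\tau}J_\beta$. Let $t$ be the additive function with value $t_j=U_\beta2^y$ on $J_\beta$.

**Decoding.** A *guess* $g$ for $\tau$ chooses a nonempty family of $d$-sets $B\not\ni i$, and a short depth-$(d+1)$ hint $g(B)$ for each. Put
$$\chi_g(\beta)=(-1)^{\sum_BC_{i,B}(g(B))_\beta}.$$
For $Z\subseteq J_\tau$, let $z_\beta$ be the fraction of $J_\beta$ lying in $Z$. We say $Z$ *detects* $g$ if
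$$\Big|\sum_{\beta\in Q_\tau}z_\beta\chi_g(\beta)\Big|\ge\gamma q_\tau/2.$$
Let $\Lambda_\tau(Z)$ be the set of hints occurring in detected guesses. If there are more than $\gamma^{-3}$ of them, set $\Lambda_\tau(Z)=\emptyset$ instead.

**The valuation.** Set $v_i(\emptyset)=0$. For $S\ne\emptyset$, set
$$v_i(S)=a_i(S)+A^i_{H_{\{i\}},\eta}(S)+\sum_\tau\max_{Z\subseteq J_\tau}\Big[2t(S\cap Z)+t(J_\tau\setminus Z)+\sum_{H\in\Lambda_\tau(Z)}A^i_{H,\sigma_\tau}(S)\Big].\tag{6}$$
This is XOS, because $\mathbf 1[S\ne\emptyset]$ is XOS and the class is closed under nonnegative combinations and maxima. It depends only on the types of $i$'s blocks, his tables, and $H_{\{i\}}$.

The attacks inside the bracket for $\tau$ have total value at most
$$\gamma^{-3}\cdot4\sigma_\tau\cdot2\delta\pi_dN\le\gamma^4\sigma_\tau q_\tau.\tag{7}$$
The probe terms contribute at most $4\eta$ per block. Consequently
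$$a_i(S)\le v_i(S)\le a_i(S)+9\eta N\le a_i(S)+2^{-n}V.\tag{8}$$

**Lemma 9.** Whp, the cutoff $\gamma^{-3}$ is not exceeded for any $Z\subseteq J_\tau$.

*Proof.* The number of guesses is $\exp(O(2^nK\delta\pi_dN))=\exp(O(\gamma^8q_\tau))$. By Lemma 8, given the types, the products $\chi_g(\beta)\chi_{g'}(\beta)$ for fixed $g\ne g'$ are independent fair signs. Their average over $Q_\tau$ exceeds $\gamma^2/100$ in absolute value with probability $\exp(-\Omega(\gamma^4q_\tau))$. So whp this happens for no pair.

Suppose $Z$ detects $l$ guesses. Add their characters, with the signs of their correlations with $z$. Cauchy–Schwarz gives
$$l\gamma/4\le\sqrt{l+l^2\gamma^2/100},$$
so $l\le20\gamma^{-2}$. Each guess contains at most $2^n$ hints, and $20\cdot2^n\le\gamma^{-1}$. ∎

The heart of the proof is the following statement.

**Proposition 10.** Fix $P\subseteq[n]$ and distinct $i,k\notin P$. Let the price vector $p$ be any function of $(v_l)_{l\in P}$. Whp, every bundle $S$ demanded by $i$ at $p$ satisfies
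$$a_i(S)\le4a_k(S)+O(2^{-n})V.$$

We prove it in the next three subsections. We may assume $a_i(S)>1$, so that $S$ contains at least two items valued by $a_i$.

### 4.3 What the seller knows

The *view* consists of the types of the blocks owned by $P$, the hints $H_B$ for $B\subseteq P$, and the tables of $P$. It determines $p$. Call a block *fresh* if its owner is outside $P$.

The tables of $P$ reveal nothing about fresh blocks beyond the rest of the view. Those with $B\subseteq P$ are determined by the known types, the known hints and independent bits. Those with $B\not\subseteq P$ are conditionally uniform by Lemma 8.

The *pattern* of a fresh block is $\xi=\{B\subseteq P:X_{\beta,B}=1\}$. Let $e(\xi)$ be the largest size of a member, with $e(\emptyset)=0$. The block's *class* is $(\xi,\theta^{e(\xi)})$. The view reveals exactly its class and $I_\beta(x_{e(\xi)})$.

It follows that, given the view, the fresh blocks are independent. In each one, $(\omega,U_\beta)$ is uniform on $I_\beta(x_{e(\xi)})\times[1,2]$. It is independent of the block's *remaining data*, namely $o,h,\theta,y_\beta$ and the flags. The conditional law of the remaining data depends only on the class.

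Define the *price level* of an item $j$ in block $\beta$ by
$$Y(j)=\min\{y\in\{0,\dots,K-1\}:p_j<U_\beta2^y\},$$
with $Y(j)=K$ if there is no such $y$. For each class $\alpha$, let $\mu_\alpha$ be the law of $Y(\omega)$ given the view, averaged over the blocks of that class. For an empty class choose it arbitrarily.

A *model block* draws its remaining data from the prior. If it is fresh and has class $\alpha$, it then draws $Y\sim\mu_\alpha$.

**Lemma 11.** Let $f\in[-1,1]$ be a function of a block's remaining data and a price level. It may depend on the view, and it vanishes on blocks that are not fresh. Let $u_\beta\ge x_{e(\xi)}$ depend only on the remaining data. Whp,
$$\sum_\beta\ \operatorname*{avg}_{j\in I_\beta(u_\beta)}f(\beta,Y(j))=N\,\mathbb E_{\rm model}[f]\pm\eta N.$$

*Proof.* Given the view and the remaining data, a uniform item of $I_\beta(u_\beta)$ has the same law as $\omega$. So the conditional mean of the sum, given the view, is $\sum_\alpha N_\alpha\mathbb E_{\rm model}[f\mid\alpha]$, where $N_\alpha$ counts the blocks of class $\alpha$.

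By Hoeffding's inequality, whp the sum is within $N^{2/3}$ of this conditional mean, and each $N_\alpha$ is within $N^{2/3}$ of its expectation. There are at most $2^{2^n}\cdot2K\le1/\gamma$ classes. The total error is at most $(1+1/\gamma)N^{2/3}\le\eta N$. ∎

For $0\le d\le n$, define
$$F_d(\theta,y)=\operatorname*{avg}_\xi\ \mu_{(\xi,\theta^{e(\xi)})}(\{0,\dots,y\}),$$
where $\xi$ ranges over all patterns with $e(\xi)\le d$. Set $F_d(\theta,y)=0$ for $y<0$. This function depends on $\theta$ only through $\theta^d$. For $d\ge1$, it is the distribution function of $Y$ in a fresh model block of height $d$ and level $\theta$. Also $F_d=F_{d-1}$ when $d>|P|$, and in particular when $d=n$.

A test $(d,\nu,y)$ **leaks** if $|F_d(\theta,y)-F_{d-1}(\theta,y)|>\varepsilon$ when $\theta^d=\nu$. The view determines which tests leak.

### 4.4 Every leak triggers an attack

**Lemma 12.** For each leaking test $\tau=(d,\nu,y)$ there is a $d$-set $B_\tau\subseteq P$, determined by the view, for which the following holds whp. The bundle $S$ contains every item whose price is below its value under $A^i_{H_{B_\tau+i},\sigma_\tau}$.

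*Proof.* In a fresh model block with $h=d$ and $\theta^d=\nu$, let $\Phi(w)$ be the probability of $Y\le y$ given that the flags of the $d$-subsets of $P$ equal $w$. The mean of $\Phi$ is $F_d(\theta,y)$, and $\Phi(0)=F_{d-1}(\theta,y)$.

Since $\Phi(0)$ is the sum of the Fourier coefficients of $\Phi$, some nonconstant coefficient has absolute value at least $\varepsilon2^{-2^n}=\gamma$. Let $\mathcal B$ be its family of sets, and choose $B_\tau\in\mathcal B$.

Let $g$ be the true guess, $g(B)=H_{B+i}$ for $B\in\mathcal B$. By (5), on $Q_\tau$ its character is $(-1)^{\sum_{B\in\mathcal B}X_{\beta,B}}$. Put $Z^*=\{j\in J_\tau:p_j<t_j\}$. These are the probe items with $Y(j)\le y$, so Lemma 11 gives
$$\Big|\sum_{\beta\in Q_\tau}z^*_\beta\chi_g(\beta)\Big|\ge(\gamma-\gamma^2)q_\tau.\tag{9}$$

Let $Z$ attain the maximum for $\tau$ in (6) at $S$. Replace both $Z$ and $S\cap J_\tau$ by $Z^*$. The bundle stays nonempty, and the items of $J_\tau$ occur in no other term of (6). On each $j\in Z\triangle Z^*$, the replacement gains utility at least $\min\{|t_j-p_j|,t_j\}$ per unit mass. It loses nothing on other probe items, and it loses at most the amount (7) in attack value. Since $S$ is demanded,
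$$\sum_{j\in Z\triangle Z^*}\operatorname{mass}(j)\min\{|t_j-p_j|,t_j\}\le\gamma^4\sigma_\tau q_\tau.\tag{10}$$

Rescale masses so that each $J_\beta$ has weight 1. By (10), the items of $Z\triangle Z^*$ with $|t_j-p_j|>\gamma^22^y$ have total weight at most $\gamma^2q_\tau$.

The variables $U_\beta$ are independent of $p$. So whp the probe items with $|t_j-p_j|\le\gamma^22^y$ have total weight at most $2\gamma^2|Q_\tau|+\eta N\le5\gamma^2q_\tau$.

Thus $\sum_\beta|z_\beta-z_\beta^*|\le6\gamma^2q_\tau$, and (9) shows that $Z$ detects $g$. By Lemma 9, $H_{B_\tau+i}\in\Lambda_\tau(Z)$. If an item in the statement were missing from $S$, adding it and keeping all the maximizers in (6) would strictly increase utility. ∎

We add one formal leaking test, of depth $0$, with stake $\eta$ and $B_\tau=\emptyset$. The conclusion of Lemma 12 holds for it because of the second term of (6).

### 4.5 The attacks cover the affordable items

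Call $(\theta,y)$, with $y<K$, **covered** if some leaking test $\tau$, of some depth $d$, satisfies
$$\sigma_\tau\,2^{x(\theta^{d+1})}\ge2^{y-1}.$$
The prefix named in $\tau$ need not be a prefix of $\theta$.

**Lemma 13.** Draw $\theta$ uniformly, and draw $Y$ from $F_n(\theta,\cdot)$. Then
$$\Pr[(\theta,Y)\text{ is covered}]\ge\tfrac12\Pr[Y\le\theta]-O(2^{-n}).$$

*Proof.* Let $d\ge0$ be the largest depth of a leaking test with stake $\eta$. Three facts hold for every $\theta$.

1. Every $y\le x_{d+1}-c$ is covered, by that test.
2. For $e>d$, the test $(e,\theta^e,\theta)$ has stake $\eta$, so it does not leak. Hence $|F_n(\theta,\theta)-F_d(\theta,\theta)|\le n\varepsilon$.
3. If $y<K$ is uncovered, its probabilities under $F_n(\theta,\cdot)$ and $F_d(\theta,\cdot)$ differ by at most $2n\varepsilon$.

For the third fact, suppose $(e,\theta^e,y)$ or $(e,\theta^e,y-1)$ leaked for some $e>d$. Its stake is not $\eta$, so it is at least $2^{y-1-x_e}$. Since $x_{e+1}\ge x_e$, that test would cover $y$.

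By facts 1 and 3, the uncovered levels $y\le\theta$ have total probability at most
$$F_d(\theta,\theta)-F_d(\theta,x_{d+1}-c)+2nK\varepsilon$$
under $F_n(\theta,\cdot)$. Draw $Y'$ from $F_d(\theta,\cdot)$. Using fact 2 and averaging over $\theta$,
$$\Pr[\text{covered}]\ge\Pr[x_{d+1}\ge Y'+c]-3nK\varepsilon.\tag{11}$$

Condition on $\theta^d=\nu$. Then $Y'$ is independent of $\theta$, and $\theta$ is uniform on a dyadic interval. For every integer $z$,
$$\Pr[x_{d+1}\ge z\mid\nu]\ge\tfrac12\Pr[\theta\ge z\mid\nu].\tag{12}$$
To see this, suppose $l\ge1$ points of the interval are at least $z$, and let $2^b\le l<2^{b+1}$. The top $2^b$ points are those that continue $\nu$ with ones until the last $b$ bits. For each of them, $x_{d+1}$ also lies among these top points.

The prefix $\theta^d$ has at most $\sum_{l\le n}\binom{10n}l\le2^{5n}$ possible values. For each value $\nu$, the joint probability of $\theta^d=\nu$ and $Y'\le\theta<Y'+c$ is at most $c/K$. Therefore
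$$\Pr[\theta\ge Y'+c]\ge\Pr[\theta\ge Y']-c2^{-5n}\ge\Pr[\theta\ge Y]-n\varepsilon-c2^{-5n}.$$
Combining this with (11) and (12) proves the lemma. ∎

*Proof of Proposition 10.* An item valued by $a_i$ occurs in no other term of (6). If it lies in $S$, its price is at most $2^\theta$, since otherwise dropping it would increase utility. Almost surely it then has $Y(j)\le\theta$. Lemma 11 gives
$$a_i(S)\le V\Pr[Y\le\theta]+\eta N.$$

Fix a covering test for each covered pair. Consider a block with owner $k$ and height $n$, and an item $j\in I_\beta(\theta)$. Suppose $(\theta,Y(j))$ is covered by $\tau$, of depth $d$. Then $j\in I_\beta(x_{d+1})$ and
$$p_j<2^{Y(j)+1}\le4\sigma_\tau2^{x_{d+1}}.$$
By Lemma 12, $j\in S$ whenever $X_{\beta,B_\tau+i}=1$.

Since $i\notin P$, this flag is not part of the pattern. In a model block of height $n$ it is a fair bit independent of $(\theta,Y)$. Lemma 11 therefore gives
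$$a_k(S)\ge\tfrac12V\Pr[\text{covered}]-\eta N.$$
Lemma 13 completes the proof. ∎

### 4.6 Conclusion

Fix the auction's coins and the bidders' tie-breaking rules. We may assume all bidders are visited, by offering infinite prices where necessary.

For each $P$ and $i\notin P$, the valuations of $P$ determine whether the auction visits exactly $P$ and then $i$. If it does, they also determine the prices offered to $i$. If it does not, define those prices to be infinite. Apply Proposition 10 to all triples $(P,i,k)$.

Let $k$ be the last bidder visited, and let $S_i$ be the bundle named by bidder $i$. Whp,
$$a_i(S_i)\le4a_k(S_i)+O(2^{-n})V$$
for every $i$, the case $i=k$ being trivial. By (8) and the additivity of $a_k$, any collection of disjoint named bundles has welfare at most
$$4a_k(M)+O(n2^{-n})V=(4+o(1))V.$$
Giving all items to one bidder yields at most $(1+o(1))V$. Giving each bidder his own blocks yields at least $(1-o(1))nV$.

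So the expected ratio of welfare to optimum is at most $(4+o(1))/n$. After averaging over the auction's coins, some fixed instance has expected welfare at most $5\,\mathrm{OPT}/n$. For any large $m$, take $n=\lfloor(\log\log m-1)/10\rfloor$ and pad with worthless items. This proves Theorem 2. ∎

## 5. What remains open

We do not know whether a constant ratio is possible for submodular bidders. Theorem 2 concerns item prices, and it does not rule out a constant ratio for XOS bidders through bundle prices or other OSP mechanisms. It shows that such a result must leave the class of mechanisms in the table of Section 1.
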